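\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[arrow,matrix]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\phz}{\varphi}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rhobar}{\overline{\rho}}
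\newcommand{\Yle}{Y^{\leq\mu,\tau}}
\newcommand{\Ycr}{Y^{\mu,\tau,\nabla}}
\newcommand{\LG}{L\mathcal{G}^{\leq\mu}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title{Crystalline Kisin modules with descent data and their local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite extension $K/\Qp$, every tame inertial type $\tau$ and every Hodge type $\mu$, we construct a local model diagram for Kisin modules with descent data in which the crystalline locus corresponds to an explicit scheme of finite type. Under a linear inequality between $\mu$ and $\tau$, which always holds for minuscule $\mu$ and is sharp for $\GL_2$ over $\Qp$, this scheme is a closed subscheme of the parahoric local model. We deduce local models for potentially crystalline deformation rings with effective genericity bounds and arbitrary ramification.
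\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a $p$-adic field. One of the few general ways to study potentially crystalline deformation rings of $G_K$ is to replace a representation by its Breuil--Kisin module, and to compare the moduli of these modules with a scheme defined by linear algebra. The method is due to Kisin \cite{Ki09} and was globalized by Pappas and Rapoport \cite{PR}. Caraiani and Levin \cite[Theorem 1.1]{CL} incorporated descent data. For a tame principal series type $\tau$, they showed that the stack $\Yle$ of Kisin modules of type $\tau$ and Hodge type at most $\mu$ (their $Y^{\mu,\tau}$) is smoothly equivalent to a parahoric local model $M(\mu)$. Hjelle \cite{Hj} extended this theorem to other reductive groups.

If $\mu$ is minuscule, this describes the singularities of Kisin's resolution of the deformation ring. For other $\mu$ the stack $\Yle$ is too large. The modules which come from potentially crystalline representations of Hodge type $\mu$ form a substack $\Ycr$, defined by a monodromy condition that involves infinitely many iterates of Frobenius. The local model diagram of \cite{CL} does not describe this substack.

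Local models for $\Ycr$ have been found in two situations. Le, Le Hung, Levin and Morra \cite[Theorem 7.3.2]{LLLM23} obtained one for $K$ unramified, $\mu$ regular and $\tau$ sufficiently generic. Their genericity condition is not explicit, and their proof uses Elkik approximation, a unibranch theorem and Taylor--Wiles patching. For trivial $\tau$ and small regular $\mu$, Pham and Yin \cite[Proposition 1.5]{PY}, building on Bartlett \cite{Ba24,Ba25}, obtained a local model for the special fiber of $\Ycr$, for a large class of split groups. A different resolution, for gaps in the weights less than $p$, is studied in \cite{BLL}.

We show that for $\GL_n$ the local model diagram can always be chosen so that it describes the crystalline locus exactly, over the ring of integers. Let $E(u)$ be the Eisenstein polynomial of a uniformizer of $K$, and let $j\in\Z/f\Z$ index the embeddings of the maximal unramified subfield. For an embedding $\kappa$ of $K$, let $h_\kappa$ be the difference between the largest and smallest entries of $\mu_\kappa$. Put
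\[
s_j=\sum_{\kappa\mid j}\max(h_\kappa-1,0),\qquad t_j=\sum_{\kappa\mid j}h_\kappa,\qquad t=\max_j t_j .
\]
At $j$, the characters of $\tau$ have exponents $x_{j,1},\dots,x_{j,n}\in\Z_{(p)}/\Z$ (see \S\ref{notation}). Let $\delta_j\in(0,1]$ be the least positive number congruent to some $x_{j,i}-x_{j,l}$ modulo $\Z$, where $i=l$ is allowed. Put
\[
\delta=\min_j\delta_j,\qquad m_j=p\delta_{j-1}-\delta_j\geq0 .
\]
For example, $m_j=p-1$ if $\tau$ is scalar. Consider the condition
\begin{equation}\label{H}\tag{H}
s_j\leq m_j\ \text{ for all } j,\ \text{ with strict inequality for some } j.
\end{equation}
Call an integer $k\geq0$ \emph{sufficient} if either $k=0$ and \eqref{H} holds, or
\[
p^{k+1}\delta>(k+3)t .
\]
Every large $k$ is sufficient.

In \S\ref{models} we define a scheme $M_k(\mu)$, which is a torsor over $M(\mu)$ under a smooth affine group, with $M_0(\mu)=M(\mu)$. A Frobenius matrix $C$ has a class $[C]\in M_k(\mu)$. The closed subscheme $M_k(\mu,\nabla)$ is the Zariski closure of the locus in characteristic $0$ where $C$ has elementary divisors $\mu$ and the logarithmic derivative of $C\phz(C)\cdots\phz^k(C)$ has at most simple poles along $E=0$.

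\begin{thm}\label{main}
Let $K$, $n$, $\mu$ and the tame type $\tau$ be arbitrary, and let $k$ be sufficient. There is a diagram of $p$-adic formal stacks
\[
\xymatrix{& \widetilde{Y}\ar[dl]_{\pi}\ar[dr]^{\Psi} & \\ \Yle & & M_k(\mu)}
\]
in which $\pi$ and $\Psi$ are smooth and surjective, and the following hold.
\begin{enumerate}
\item $\pi^{-1}(\Ycr)=\Psi^{-1}(M_k(\mu,\nabla))$. In particular, $\Ycr$ is smoothly equivalent to the $p$-adic completion of $M_k(\mu,\nabla)$.
\item A point of the special fiber of $\Yle$ with Frobenius matrix $C$ lies in $\Ycr$ if and only if $[C]$ lies in $M_k(\mu,\nabla)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Composing $\Psi$ with $M_k(\mu)\to M(\mu)$ gives a local model diagram as in \cite{CL}, for every $\mu$. If $\mu$ is minuscule, then \eqref{H} holds for every $\tau$, because $\sum_j m_j=(p-1)\sum_j\delta_j>0$. In that case $M_0(\mu,\nabla)=M(\mu)$ and $\Ycr=\Yle$.
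\end{rmk}

Next we pass to Galois representations. For $\rhobar:G_K\to\GL_n(\F)$, let $R^{\mu,\tau}_{\rhobar}$ be the potentially crystalline lifting ring, and let $\Theta:X_{\rhobar}\to\Spec R^{\mu,\tau}_{\rhobar}$ be Kisin's flat resolution. Call two complete local rings \emph{equivalent} if they become isomorphic after an unramified extension of coefficients and the adjunction of formal variables.

\begin{thm}\label{galois}
\begin{enumerate}
\item Assume either \eqref{H}, or that the cyclotomic character is not a Jordan--H\"older factor of $\ad\rhobar$. Let $k$ be sufficient. Then the complete local ring of $X_{\rhobar}$ at any closed point is equivalent to a complete local ring of $M_k(\mu,\nabla)$.
\item Assume that $t_j\leq m_j$ for all $j$, with strict inequality for some $j$. Then $\Theta$ is an isomorphism. Hence $R^{\mu,\tau}_{\rhobar}$, if nonzero, is equivalent to a complete local ring of the projective scheme $M_0(\mu,\nabla)$.
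\end{enumerate}
\end{thm}

\begin{rmk}
Suppose that $K$ is unramified. Up to conventions, $M_0(\mu,\nabla)$ is the model $M(\lambda,\nabla_{\mathbf a})$ of \cite{LLLM23} when $\tau$ is generic. If $\tau$ is $N$-generic in their sense, the base $p$ expansions of its exponents give $p\delta_{j-1}>N$, and hence $m_j\geq N$. So $(\max_\kappa h_\kappa+1)$-genericity is enough in part (2), and $\mu$ need not be regular. At the other extreme, for trivial $\tau$ the bound in part (2) is the Fontaine--Laffaille bound.

For any $K$, trivial $\tau$ and regular $\mu$, condition \eqref{H} is the bound of \cite{PY}. Theorem \ref{main}(2) then recovers their comparison of special fibers for $\GL_n$, and Theorem \ref{main}(1) lifts it to characteristic $0$.
\end{rmk}

One would like to take $k=0$ in all cases. This is impossible, and in the first case \eqref{H} is exactly the right condition.

\begin{thm}\label{sharp}
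Let $K=\Qp$ with uniformizer $-p$, let $n=2$, and let $\tau$ be a sum of two powers of the Teichm\"uller character. Then the conclusion of Theorem \ref{main} holds with $k=0$ if and only if \eqref{H} holds. If $\tau$ is trivial and $\mu=(p,0)$, then $M_0(\mu,\nabla)\cong\mathbb{P}^1$ but $\Ycr$ is not smooth, so the two are not smoothly equivalent by any diagram.
\end{thm}

\begin{rmk}
The idea of the proof of Theorem \ref{main} is to move the whole ambient space, instead of comparing two sets of equations inside it. We construct a gauge transformation $g(C)\equiv1\bmod\varpi$ in the parahoric group such that $C$ satisfies the true monodromy condition if and only if $Cg(C)$ satisfies the truncated one. Right multiplication by the parahoric group preserves $M(\mu)$, and smoothness can be checked modulo $\varpi$. The singularities of $M_k(\mu,\nabla)$ therefore play no role. The truncated condition for $k=0$ is taken from \cite{LLLM18,LLLM23}. We do not address the unibranch property studied in \cite{LLLM23}, wild types, or groups other than $\GL_n$.
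\end{rmk}

\subsection{Overview of the paper}
Section \ref{models} defines the local models. Section \ref{kisin} constructs charts on $\Yle$ and recalls Kisin's criterion for crystallinity. Section \ref{smooth} constructs the gauge transformation and proves Theorem \ref{main}. Section \ref{locus} proves Theorems \ref{sharp} and \ref{galois}.

\subsection{Notation}\label{notation}
Let $K_0\subset K$ be the maximal unramified subfield, $W$ its ring of integers, $f=[K_0:\Qp]$ and $e=[K:K_0]$. Let $E(u)\in W[u]$ be the minimal polynomial of a uniformizer $\pi_K$. Fix $d$ prime to $p$ and a finite unramified extension $K'/K$ containing the $d$th roots of unity. Let $W'$ be the Witt ring of its residue field. Put $L=K'(\pi_L)$ with $\pi_L^d=\pi_K$. Let $\Delta=\Gal(L/K)$, let $I\subset\Delta$ be the inertia group, and put $\omega(g)=g(\pi_L)/\pi_L$.

The coefficient field $F/\Qp$ is finite and contains all conjugates of $L$. It has integers $\La$, uniformizer $\varpi$ and residue field $\F$. We normalize the valuation by $\val(p)=e$. The symbol $\La'$ denotes the integers in a finite extension $F'/F$. Fix $\sigma_0:W\to\La$, put $\sigma_j=\sigma_0\circ\phz^{-j}$, and extend each $\sigma_j$ to an embedding $\sigma_j'$ of $W'$. For $\kappa:K\to F$ we write $\kappa\mid j$ if $\kappa$ extends $\sigma_j$, and $\pi_\kappa=\kappa(\pi_K)$. We identify $W\otimes_{\Z_p}\La$ with $\prod_j\La$, and use a superscript $(j)$ for the $j$th component.

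A tame type is a representation $\tau:I\to\GL_n(\La)$ isomorphic to all its $\Delta$-conjugates. Every tame inertial type of $K$ is of this form for a suitable $L$. Its exponents $x_{j,i}\in\frac1d\Z/\Z$ are defined by $\tau\cong\bigoplus_i(\sigma_j'\circ\omega)^{dx_{j,i}}$.

The cyclotomic character has Hodge--Tate weight $-1$. Twisting by a Kisin module of rank one, or by a crystalline character, changes $\mu=(\mu_\kappa)$ by any given central cocharacter. We therefore assume that the smallest entry of each $\mu_\kappa$ is $0$. Define $E_\mu,H\in(W\otimes\La)[u]$ by
\[
E_\mu^{(j)}=\prod_{\kappa\mid j}(u-\pi_\kappa)^{h_\kappa},\qquad H^{(j)}=\prod_{\kappa\mid j}(u-\pi_\kappa)^{\max(h_\kappa-1,0)} .
\]
Their degrees are $t_j$ and $s_j$, and $E_\mu$ divides $EH$.

\section{Local models}\label{models}

Let $g\in\Delta$ act on $W'[v]$ in the natural way on $W'$ and by $v\mapsto\omega(g)v$. This commutes with the Frobenius $\phz$, which sends $v$ to $v^p$. Put $u=v^d$.

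A $W'\otimes\La$-module with a semilinear action of $\Delta$ is determined by its components at the $\sigma_j'$, which are arbitrary representations of $I$. Let $D$ be the module for which all of these equal $\tau$. Every component of $D$, and so of $\phz^*D$, is isomorphic to $\tau$. We fix an equivariant isomorphism $\phz^*D\cong D$ and define
\[
\cA=\bigl(\End_{W'\otimes\La}(D)[v]\bigr)^{\Delta}=\prod_j\cA^{(j)} .
\]
This algebra is graded by $\frac1d\Z_{\geq0}$, with $u$ in degree $1$. It carries $\phz$ and the derivation $\partial=u\frac{d}{du}$, which is multiplication by $r$ on $\cA_r$. We have $\partial\phz=p\phz\partial$.

Concretely, $\cA^{(j)}$ consists of the matrices whose $(i,l)$ entry is a $\La$-linear combination of the $u^r$ with $r\geq0$ and $r\equiv x_{j,l}-x_{j,i}\bmod\Z$. So $\delta_j$ is its least positive degree. Choose the $x_{j,i}$ in $[0,1)$ and conjugate by $\diag(u^{x_{j,i}})$. This identifies $\cA^{(j)}$ with the matrices over $\La[u]$ which preserve a fixed flag modulo $u$. Thus $\cG=\cA^\times$ is the parahoric group scheme used in \cite{PZ,Le,CL}.

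\begin{lemma}\label{degrees}
We have $m_j\geq0$. If $\cA^{(j)}_r\neq0$ and $0<r<p\delta_{j-1}$, then $r$ is a $p$-adic unit.
\end{lemma}
\begin{proof}
Frobenius is an equivariant bijection $\End(D)v^c\to\End(D)v^{pc}$. It therefore induces isomorphisms $\cA_r^{(j-1)}\cong\cA^{(j)}_{pr}$ for all $r\in\frac1d\Z_{\geq0}$. Both statements follow.
\end{proof}

For a $\La$-algebra $R$, put $\cA_R=\cA\otimes_\La R$. Let $\Gr(R)$ be the set of left $\cA_R$-submodules $\cL\subset\cA_R[1/E]$ which are \'etale locally free of rank one and satisfy $\cL[1/E]=\cA_R[1/E]$. This is the ind-projective affine Grassmannian of $\cG$ from \cite{PZ,Le}, with cosets written as in \cite{LLLM23}.

Choose a $d$th root of $\pi_\kappa$ and put $z=u-\pi_\kappa$. The completion of $\cA^{(j)}[1/p]$ at $\pi_\kappa$ is then $M_n(F[\![z]\!])$, with $\partial=(z+\pi_\kappa)\frac{d}{dz}$. Hence
\[
\Gr[1/p]=\prod_\kappa L^+\GL_n\backslash L\GL_n .
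\]
Let $S(\mu)$ be the product of the Schubert varieties of the $z^{\mu_\kappa}$, and let $M(\mu)$ be its Zariski closure in $\Gr$. Points of $M(\mu)$ satisfy $E_\mu\cA_R\subset\cL\subset\cA_R$, because this closed condition holds on $S(\mu)$. Let $\cF_\mu\subset S(\mu)$ be the product of the orbits of the $z^{\mu_\kappa}$ under right multiplication by constant matrices. It is a product of partial flag varieties, and it equals $S(\mu)$ if $\mu$ is minuscule.

\begin{lemma}\label{horizontal}
The class of $\Pi\in\prod_\kappa\GL_n(F'(\!(z)\!))$ lies in $\cF_\mu$ if and only if, at each $\kappa$, the matrix $\Pi$ has elementary divisors $\mu_\kappa$ and $\partial\Pi\cdot\Pi^{-1}$ has at most a simple pole.
\end{lemma}
\begin{proof}
The condition on the pole says that the lattice spanned by the rows of $\Pi$ is stable under $z\frac{d}{dz}$. In characteristic $0$ this means that the lattice is homogeneous in $z$. Equivalently, it is spanned by the rows of $z^\nu\gamma$ for some $\nu\in\Z^n$ and $\gamma\in\GL_n(F')$.
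\end{proof}

Fix $k\geq0$ and define $Q\in(W\otimes\La)[u]$ by
\[
Q^{(j)}=\prod_{i=1}^k\ \prod_{\kappa\mid j+i}\bigl(u-\pi_\kappa^{p^i}\bigr)^{h_\kappa} .
\]
Then $E_\mu$ divides $\phz^i(Q)$ for $1\leq i\leq k$. Let $\cG_Q$ be the smooth affine group $R\mapsto(\cA_R/Q)^\times$. Let $M_k(\mu)$ be the $\cG_Q$-torsor over $M(\mu)$ of pairs $(\cL,\ell)$, where $\ell$ generates $\cL/Q\cL$.

After inverting $p$, the polynomials $Q$ and $E$ are coprime. So $\ell$ is then a unit of $\cA_R/Q$, and $\phz^i(\ell)$ defines a unit of $\cA_R/E_\mu$ for $1\leq i\leq k$. Such units act on $S(\mu)$ on the right. We obtain a morphism
\[
\per_k:M_k(\mu)[1/p]\to S(\mu),\qquad(\cL,\ell)\mapsto\cL\,\phz(\ell)\cdots\phz^k(\ell).
\]

\begin{defn}
The local model $M_k(\mu,\nabla)$ is the Zariski closure of $\per_k^{-1}(\cF_\mu)$ in $M_k(\mu)$.
\end{defn}

The map $(\per_k,\ell)$ identifies $M_k(\mu)[1/p]$ with $S(\mu)\times\cG_{Q,F}$. So $M_k(\mu,\nabla)$ is an integral scheme, flat and of finite type over $\La$, with smooth generic fiber $\cF_\mu\times\cG_{Q,F}$. For $k=0$ it is a projective degeneration of $\cF_\mu$ inside $M(\mu)$.

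\section{Kisin modules with descent datum}\label{kisin}

In this section and the next, schemes over $\La$ are identified with their $p$-adic completions. For a $p$-adically complete $\La$-algebra $R$, put $\hA_R=\prod_r\cA_r\otimes R$ and $L^+\cG(R)=\hA_R^\times$. For $R$ with $p$ nilpotent, let $\LG(R)$ be the set of $C\in\hA_R[1/E]^\times$ whose lattice $\hA_RC$ lies in $M(\mu)$. We extend this to complete $R$ by taking limits. Then $\LG$ is an $L^+\cG$-torsor over $M(\mu)$. It is also stable under right multiplication by $L^+\cG$, by \cite[\S 2]{CL} or directly by flatness. For $C\in\LG(R)$, the elements
\[
C,\qquad C^*=E_\mu C^{-1},\qquad C^\dagger=EH\,C^{-1}
\]
lie in $\hA_R$. The lattice of $C$, together with its generator $C$, gives the point $[C]\in M_k(\mu)$. If $R=\La'$, then $\per_k[C]$ is the class of $C\phz(C)\cdots\phz^k(C)$.

A \emph{Kisin module of type $\tau$} over $R$ is a projective $(W'\otimes R)[\![v]\!]$-module $\fM$ of rank $n$, with a semilinear action of $\Delta$ and an equivariant isomorphism $\phz^*\fM[1/E]\cong\fM[1/E]$, such that every component of $\fM/v\fM$ is locally isomorphic to $\tau\otimes R$. Since $|I|$ is prime to $p$, such a module is locally on $R$ equivariantly isomorphic to $D\otimes(W'\otimes R)[\![v]\!]$. Its Frobenius is then a matrix $C\in\hA_R[1/E]^\times$, well defined up to $C\mapsto\gamma^{-1}C\phz(\gamma)$ with $\gamma\in L^+\cG(R)$. The modules with $C\in\LG$ form the stack
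\[
\Yle=[\LG/_{\phz}\,L^+\cG].
\]

For an integer $c\geq1$ put $\cK_c=1+u^c\hA$ and $Z_c=\cK_c\backslash\LG$. The latter is a torsor over $M(\mu)$ under the smooth group $L^+\cG/\cK_c$. The following is a form of the results of \cite[\S 2]{PR} and \cite[\S 4]{CL}. We give the proof because $\tau$ need not be a principal series type.

\begin{prop}\label{charts}
Each $\Yle\otimes\La/\varpi^a$ is an algebraic stack of finite type with affine diagonal. For $c>t$ there are a $\La$-flat affine formal scheme $\widetilde Y=\Spf R$, topologically of finite type, and an element $C\in\LG(R)$, such that the induced map $\widetilde Y\to Z_c$ is \'etale and surjective, and the induced map $\pi:\widetilde Y\to\Yle$ is smooth and surjective.
\end{prop}
\begin{proof}
Work modulo $\varpi^a$. Then $E_\mu$ divides $u^{at}$, so $C^{-1}\in u^{-at}\hA$. Let $b>at$ and $\gamma'\in\cK_b$. The map $\gamma\mapsto C\phz(\gamma)C^{-1}\gamma'^{-1}$ is a $u$-adic contraction of $\cK_b$. So there is a unique $\gamma\in\cK_b$ with $\gamma^{-1}C\phz(\gamma)=\gamma'C$. Thus $\cK_b$ acts freely by $\phz$-conjugation, and its orbits are the left cosets. Therefore, modulo $\varpi^a$, the stack $\Yle$ is the quotient of $Z_b$ by $L^+\cG/\cK_b$. This proves the first statement.

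Choose an affine \'etale cover $V\to M(\mu)$ over which the torsor $\LG$ has a section $C_V$. Let $\mathcal{H}$ be the smooth scheme of elements of $\bigoplus_{r<c}\cA_r$ with invertible constant term. Put $\widetilde Y=\mathcal{H}\times V$ and $C=\gamma C_V$, where $\gamma$ is the universal element of $\mathcal{H}$. This is \'etale and surjective over $Z_c$. By the case $a=1$ above, $\pi$ is smooth and surjective modulo $\varpi$. Since $\widetilde Y$ is $\La$-flat, $\pi$ is smooth by the fibral criterion for flatness.
\end{proof}

Choose compatible $p$-power roots of $\pi_L$. Their $d$th powers define $K_\infty/K$, and we have $G_K=G_LG_{K_\infty}$. The embedding $W'[\![v]\!]\to\Ainf$ with $v\mapsto[\pi_L^\flat]$ is $G_{K_\infty}$-equivariant. For $\fM\in\Yle(A)$ with $A$ finite over $\La$, the module
\[
T(\fM)=\bigl(\fM\otimes W(\mathbb{C}_p^\flat)\bigr)^{\phz=1}
\]
is a representation of $G_{K_\infty}$ which is locally free of rank $n$ over $A$. Its formation commutes with base change \cite[Lemma 1.2.7]{Ki09}.

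\begin{defn}
A point $\fM\in\Yle(\La')$ is \emph{crystalline of type $\mu$} if $T(\fM)[1/p]$ extends to a representation of $G_K$ which is crystalline over $L$ and has Hodge type $\mu$. The stack $\Ycr$ is the $\La$-flat reduced closed substack of $\Yle$ whose $\La'$-points, for all $\La'$, are exactly these modules.
\end{defn}

The extension is unique by \cite[Corollary 2.1.14]{Ki06}, because $G_K=G_LG_{K_\infty}$. Its inertial type is $\tau$. A flat reduced $\La$-algebra which is topologically of finite type embeds in the product of its $\La'$-points, so $\Ycr$ is unique. Its existence will follow from the proof of Theorem \ref{main}.

For $C\in\LG(\La')$ there is a unique formal series $N\in\prod_{r>0}\cA_r\otimes F'$ with
\begin{equation}\label{Neq}
NC+\partial C=p\,C\phz(N),
\end{equation}
since the constant term of $C$ is invertible over $F'$ and $\phz$ raises degrees. The operator $\partial+N$ is Kisin's connection. The series $N$ is meromorphic on the open unit disc, with poles only at zeros of the $\phz^i(E)$ for $i\geq0$ \cite[Lemma 1.3.10]{Ki06}.

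\begin{prop}\label{criterion}
The Kisin module with matrix $C\in\LG(\La')$ is crystalline of type $\mu$ if and only if, at each $\pi_\kappa$, the matrix $C$ has elementary divisors $\mu_\kappa$ and $N$ has at most a simple pole.
\end{prop}
\begin{proof}
This is Kisin's criterion, in the form used in \cite[\S 5]{LLLM18}. By \cite[Corollary 1.3.15]{Ki06}, a Kisin module over $L$ comes, up to isogeny, from a crystalline representation of $G_L$ if and only if its connection has at most logarithmic poles. The Hodge type is then given by the elementary divisors of Frobenius along $E=0$. Away from $E=0$ the matrix $C$ is invertible, and away from $v=0$ the map $\phz$ is \'etale. So \eqref{Neq} shows that it is enough to test the poles along $E=0$.

Suppose that the criterion holds. The associated filtered $\phz$-module inherits the action of $\Delta$ by functoriality, and so defines a representation of $G_K$. Its restriction to $G_{K_\infty}$ is $T(\fM)[1/p]$, because the comparison isomorphism over $B_{\mathrm{cris}}$ is $G_{K_\infty}$-equivariant.
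\end{proof}

\section{Smooth modification}\label{smooth}

The main step is the following statement about families.

\begin{prop}\label{gauge}
Let $k$ be sufficient. Let $R$ be a flat, $p$-adically complete $\La$-algebra, and let $C\in\LG(R)$. There exists $g\in1+\varpi\hA_R$ with the following property. For every $x:R\to\La'$, the Kisin module with matrix $C_x$ is crystalline of type $\mu$ if and only if $[C_xg_x]\in M_k(\mu,\nabla)$.
\end{prop}

We prove it by working on the closed disc of radius $|\pi_K|$. For $a\in R[1/p]$ put $\val(a)=\val(\varpi)\cdot\sup\{i:a\in\varpi^iR\}$, and extend this to $\cA_r\otimes R[1/p]$ using any basis of $\cA_r$. For a series $X=\sum_rX_r$ with $X_r\in\cA_r\otimes R[1/p]$, put
\[
w(X)=\inf_r\bigl(r+\val X_r\bigr),\qquad w_j(X)=w(X^{(j)}).
\]
The series with $r+\val X_r\to\infty$ form a Banach algebra $\cB$, and $w$ takes values in a discrete set. We have $\hA_R\subset\cB$, and $w\geq0$ on $\hA_R$. Write $\cB_{>b}$ for the ideal of series supported in degrees $>b$. We use the following facts.
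\begin{enumerate}
\item[(a)] $w(XX')\geq w(X)+w(X')$ and $w(\partial X)\geq w(X)$.
\item[(b)] If $X$ is supported in degrees $\geq b$, then $w(\phz^iX)\geq w(X)+(p^i-1)b$.
\item[(c)] For $i\geq1$, the element $u^{p^i}-\pi_\kappa$ is a unit, and its inverse has $w=-1$. Hence $w(p\phz(E)^{-1})=0$ and $w(\phz^i(C)^{-1})\geq-t$.
\end{enumerate}

\begin{lemma}\label{division}
Let $G\in\La[u]$ be monic of degree $s$, with all roots of valuation $1$, and let $b\geq0$. Every $X\in\cB^{(j)}_{>b}$ can be written uniquely as $X=G\quo(X)+\rem(X)$, with $\quo(X)\in\cB^{(j)}_{>b}$ and $\rem(X)$ supported in degrees $(b,b+s]$. We have
\[
w(\quo X)\geq w(X)-s,\qquad w(\rem X)\geq w(X).
\]
If $X\in\hA_R$, then $\quo(X)\in\hA_R$.
\end{lemma}
\begin{proof}
The part of $\cA^{(j)}$ in degrees $>b$ is free over $\La[u]$, with a homogeneous basis in degrees $(b,b+1]$. Apply Weierstrass division to each coordinate. For the estimates, note that $G/\pi_\kappa^s$ is a monic integral polynomial in $u/\pi_\kappa$. For the last statement, note that $G$ is a distinguished polynomial in $u$.
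\end{proof}

\begin{proof}[Proof of Proposition \ref{gauge} when $k=0$ and \eqref{H} holds]
We divide by $H$ in $\cB_{>0}$. For $\theta\in\cB_{>0}$ put
\[
B(\theta)=p\,\phz(E)^{-1}\phz(\theta),\qquad\Omega(\theta)=\bigl(-\partial C+C\,B(\theta)\bigr)C^\dagger\in\cB_{>0}.
\]
At a $\La'$-point, the substitution $\theta=EN$ turns \eqref{Neq} into
\begin{equation}\label{thetaeq}
H\theta=\Omega(\theta).
\end{equation}
The only possible poles of $N$ on our disc are the $\pi_\kappa$. So they are at most simple if and only if \eqref{thetaeq} has a solution in $\cB_{>0}$.

\emph{Step 1: a connection on the whole family.} We discard the remainder in \eqref{thetaeq} and solve
\begin{equation}\label{fixed}
\theta=\quo(\Omega(\theta))=\theta^\circ+\Phi(\theta),
\end{equation}
where $\theta^\circ=\quo(-\partial C\cdot C^\dagger)$ and $\Phi(\theta)=\quo(CB(\theta)C^\dagger)$. The series $\theta^\circ$ is integral and has no constant term, so $w_j(\theta^\circ)\geq\delta_j$. By (b) and (c),
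\begin{equation}\label{Bbound}
w_j(B(\theta))\geq w_{j-1}(\theta)+(p-1)\delta_{j-1}.
\end{equation}
Lemma \ref{division} then gives
\[
w_j(\Phi\theta)-\delta_j\ \geq\ w_{j-1}(\theta)-\delta_{j-1}+(m_j-s_j).
\]
By \eqref{H}, the linear map $\Phi^f$ is a strict contraction. So \eqref{fixed} has a unique solution $\theta=\sum_i\Phi^i(\theta^\circ)$, and $w_j(\theta)\geq\delta_j$. This solution commutes with base change. Any solution of \eqref{thetaeq} also solves \eqref{fixed}. Therefore, at a $\La'$-point, $N$ has at most simple poles if and only if $\Omega(\theta)\in H\cB_{>0}$.

\emph{Step 2: trivializing the connection modulo $H$.} Put $B=B(\theta)$. By \eqref{Bbound},
\[
w_j(B)\geq p\delta_{j-1}>m_j\geq s_j .
\]
By Lemma \ref{degrees}, $\partial$ is an isometric automorphism of the part of $\cB^{(j)}$ in degrees $(0,s_j]$. As $w(B)>0$, the equation
\[
y=-\partial^{-1}\rem\bigl(B(1+y)\bigr)
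\]
has a unique solution $y$ in these degrees, and $w_j(y)\geq w_j(B)>s_j$. So every coefficient of $y$ has positive valuation. Thus $g=1+y$ lies in $1+\varpi\hA_R$, and
\[
\partial g\cdot g^{-1}=-B+HX\quad\text{for some }X\in\cB_{>0}.
\]

\emph{Step 3: comparison.} We compute
\[
EH\,\partial(Cg)(Cg)^{-1}=\bigl(\partial C+C\,\partial g\cdot g^{-1}\bigr)C^\dagger=-\Omega(\theta)+H\,CXC^\dagger .
\]
So at a $\La'$-point, $\partial(Cg)(Cg)^{-1}$ has at most simple poles at the $\pi_\kappa$ if and only if $H$ divides $\Omega(\theta)$. By Step 1, this holds if and only if $N$ has at most simple poles. The matrices $C$ and $Cg$ have the same elementary divisors. We conclude by Lemma \ref{horizontal} and Proposition \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauge} when $p^{k+1}\delta>(k+3)t$]
Let $C_0$ be the constant term of $C$. Put
\[
P_i(C)=\phz(C)\phz^2(C)\cdots\phz^i(C),\qquad P_i=P_i(C),\qquad\xi_i=P_i\cdot P_i(C_0)^{-1},
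\]
with $P_0=1$. By (c), $w(P_i^{-1})\geq-it$ and $w(\phz^i(C_0)^{-1})\geq-t$. We have
\[
\xi_i\xi_{i-1}^{-1}-1=P_{i-1}\,\phz^i(C-C_0)\,\phz^i(C_0)^{-1}P_{i-1}^{-1}.
\]
This is supported in degrees $\geq p^i\delta$ and has $w\geq p^i\delta-it$. So the $\xi_i$ converge to some $\xi\in\cB^\times$. The matrix $\Xi=C\xi$ satisfies $\Xi=C\phz(\Xi)\phz(C_0)^{-1}$. Differentiating, we see that at any $\La'$-point the solution of \eqref{Neq} is
\begin{equation}\label{NXi}
N=-\partial\Xi\cdot\Xi^{-1}.
\end{equation}

Consider the complete group
\[
\cU=\{1+y:\ y\in\cB_{>t},\ w(y)>2t\}.
\]
The hypothesis gives $p^i\delta>(i+2)t$ for all $i\geq k+1$, by induction on $i$. Hence $\eta=\xi\xi_k^{-1}$ lies in $\cU$. For $g\in\cU$ put
\[
\Gamma(g)=P_k(Cg)P_k^{-1}=\bigl(P_1\phz(g)P_1^{-1}\bigr)\cdots\bigl(P_k\phz^k(g)P_k^{-1}\bigr).
\]
If $y\in\cB_{>t}$ and $i\geq1$, then by (b)
\[
w\bigl(P_i\phz^i(y)P_i^{-1}\bigr)\geq w(y)+(p^i-1)(t+\tfrac1d)-it\geq w(y)+\tfrac1d .
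\]
So $\Gamma$ maps $\cU$ to itself and is a strict contraction. Now divide by $E_\mu$ in $\cB_{>t}$. The map
\[
g\mapsto1+\rem\bigl(\eta\,\Gamma(g)^{-1}-1\bigr)
\]
is also a strict contraction of $\cU$. Let $g$ be its fixed point. Then $g-1$ is supported in degrees $\leq2t$ and has $w>2t$, so $g\in1+\varpi\hA_R$.

By construction, $g\Gamma(g)\eta^{-1}$ is a unit of $\cB$ of the form $1+E_\mu X$. Therefore
\[
Cg\,P_k(Cg)=C(1+E_\mu X)\,\eta P_k=(1+CXC^*)\cdot\Xi\cdot P_k(C_0).
\]
Specialize to a $\La'$-point. The first factor on the right is regular at each $\pi_\kappa$, and it is invertible there because it is conjugate to $1+E_\mu X$. The last factor is constant. So $\per_k[Cg]\in\cF_\mu$ if and only if the class of $\Xi$ lies in $\cF_\mu$. Since $\Xi$ and $C$ have the same elementary divisors, we conclude by \eqref{NXi}, Lemma \ref{horizontal} and Proposition \ref{criterion}.
\end{proof}

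\begin{proof}[Proof of Theorem \ref{main}]
Choose $c>\max(k,1)\,t$, and let $\widetilde Y=\Spf R$ and $C$ be as in Proposition \ref{charts}. Let $g$ be given by Proposition \ref{gauge}, and define
\[
\Psi=[Cg]:\widetilde Y\to M_k(\mu).
\]
Modulo $\varpi$ we have $g=1$, and $Q$ divides $u^c$. So the reduction of $\Psi$ is the composite of the \'etale surjection $\widetilde Y_\F\to Z_{c,\F}$ with the map $Z_{c,\F}\to M_k(\mu)_\F$. The latter is a torsor under the smooth kernel of $(\cA_\F/u^c)^\times\to(\cA_\F/Q)^\times$. Since $\widetilde Y$ is $\La$-flat, $\Psi$ is smooth and surjective.

Put $\widetilde Y^\nabla=\Psi^{-1}(M_k(\mu,\nabla))$. The $p$-adic completion of $M_k(\mu,\nabla)$ is flat, and it is reduced by excellence. Both properties are preserved by smooth morphisms, so they hold for $\widetilde Y^\nabla$. By Proposition \ref{gauge}, its $\La'$-points are exactly the points of $\widetilde Y$ whose Kisin module is crystalline of type $\mu$.

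The two pullbacks of $\widetilde Y^\nabla$ to $\widetilde Y\times_{\Yle}\widetilde Y$ are flat and reduced, and they have the same $\La'$-points for all $\La'$. So they are equal, and $\widetilde Y^\nabla$ descends to a closed substack of $\Yle$. This substack has the defining properties of $\Ycr$, which proves (1).

The two conditions in (2) define closed subschemes of $Z_{c,\F}$. By (1), these agree after pullback to the \'etale cover $\widetilde Y_\F$. This proves (2).
\end{proof}

\begin{rmk}
In \cite{CL} the local model is written as $\LG/L^+\cG$, with cosets on the other side. Our chart $\widetilde Y$ is also smooth over this scheme. Indeed, modulo $\varpi$ we have $C^{-1}\cK_cC\subset L^+\cG$, so the torsor $\LG\to\LG/L^+\cG$ factors through $Z_c$.
\end{rmk}

\section{The crystalline locus}\label{locus}

\subsection{Special fiber: sharpness of the bound}

We prove Theorem \ref{sharp}. Here $E=u+p$, $d=p-1$, and we drop the index $j$. The number $m=(p-1)\delta$ is an integer with $1\leq m\leq p-1$, so $\delta$ is a $p$-adic unit. Condition \eqref{H} says that $s<m$. Assume that $s\geq m$, and write $\mu=(h,0)$ with $h=s+1$. We will show that Theorem \ref{main}(2) fails for $k=0$.

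Order the characters of $\tau$ so that $u^\delta$ occurs in the $(1,2)$ entry of $\cA$. For a unit $a$ and an integral series $y$ in that entry, put
\[
C_{a,y}=\begin{pmatrix}a&y\\0&E^h\end{pmatrix}\in\LG,\qquad\text{so that}\qquad\partial C_{a,y}\cdot C_{a,y}^{-1}=\begin{pmatrix}0&\partial y/E^h\\0&hu/E\end{pmatrix}.
\]
Let $\cT$ be the $(1,2)$ entry of $\cB_{>0}$. The solution of \eqref{Neq} for $C_{a,y}$ has first column zero, and its $(2,2)$ entry is $\nu=-h\sum_{i\geq0}p^i\phz^i(u/E)$. Put $b=p\phz(\nu)$, so that $w(b)>0$. Write the $(1,2)$ entry as $\theta/E$. By Proposition \ref{criterion}, $C_{a,y}$ is crystalline of type $\mu$ if and only if
\begin{equation}\label{rank2}
(\partial-b)y+E^s\theta=a\,B(\theta)
\end{equation}
has a solution $\theta\in\cT$. In particular $C_{a,0}$ is crystalline.

\begin{proof}[The case $s>m$]
Apply $\phz$-conjugation by $\left(\begin{smallmatrix}1&u^\delta\\0&1\end{smallmatrix}\right)$ to $C_{1,0}$. We get a crystalline matrix whose class is $[C_{1,u^{p\delta}}]$. Suppose that the reduction of this class lies in $M_0(\mu,\nabla)$. By flatness it lifts to a $\La'$-point of $M_0(\mu,\nabla)$. After row operations, this point is $[C_{1,y}]$ with $y\equiv u^{p\delta}$ modulo the maximal ideal.

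By Lemma \ref{horizontal}, $\partial y=E^sq$ with $q\in u^\delta\La'[\![u]\!]$. The reduction of $\partial y$ is zero, so that of $q$ is zero as well. Hence
\[
w(\partial y)>s+\delta\geq p\delta+1 .
\]
But the coefficient of $u^{p\delta}$ in $\partial y$ has valuation $1$, so $w(\partial y)\leq p\delta+1$. This is a contradiction.
\end{proof}

\begin{proof}[The case $s=m$]
Every $\overline\F$-point $[C]$ of $M_0(\mu,\nabla)$ satisfies
\begin{equation}\label{naive}
u\,\partial C\cdot C^{-1}\in\hA_{>0}.
\end{equation}
Indeed, on a lift to $\La'$ the integral series $\partial C\cdot C^\dagger$ is divisible by $H$, and the quotient is integral by Lemma \ref{division}. For $C_{a,y}$, condition \eqref{naive} says that $u^{s+\delta}=u^{p\delta}$ divides $\partial y$.

Take $R=\La$, and let $\mathcal{P}\subset\cT$ be spanned by the $u^{\delta+i}$ with $0\leq i<s$. These exponents are units, by Lemma \ref{degrees}. Give $\mathcal{P}\oplus\cT$ the valuation $\min(w(y),w(\theta)+s)$. By Lemma \ref{division}, and since $w(b)>0$, the map
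\[
\mathcal{D}:\mathcal{P}\oplus\cT\to\cT,\qquad(y,\theta)\mapsto(\partial-b)y+E^s\theta
\]
is an isometric isomorphism. Let $U(\theta)$ be the second component of $\mathcal{D}^{-1}(B(\theta))$, and let $\theta_\delta$ be the coefficient of $u^\delta$ in $\theta$. Up to terms with $w>w(\theta)+s$, we have $B(\theta)=\theta_\delta u^{p\delta}$. Also $\quo(u^{p\delta})=u^\delta$. Hence
\[
U(\theta)=\theta_\delta u^\delta+U'(\theta),
\]
where $U'$ is a linear strict contraction.

It follows that $\theta\mapsto U(\theta)/U(\theta)_\delta$ is a strict contraction of the set $\{\theta:\theta_\delta=1,\ w(\theta)=\delta\}$. Its fixed point satisfies $U(\theta)=a^{-1}\theta$ for some $a\in1+\varpi\La$. So \eqref{rank2} holds for this $a$, this $\theta$ and some $y\in\mathcal{P}$. Comparing coefficients of $u^\delta$ shows that $y\neq0$.

Rescale $(y,\theta)$ so that $y$ is integral with nonzero reduction $\bar y$. Then $C_{a,y}$ is crystalline. But $\partial\bar y$ is nonzero and supported in degrees $<p\delta$. So $C_{1,\bar y}$ lies in $\Ycr$ and violates \eqref{naive}.
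\end{proof}

\begin{proof}[The case of trivial $\tau$ and $h=p$]
Here $\delta=1$ and $s=m=p-1$. The orbit of $\diag(1,E^p)$ under constant matrices is a closed copy of $\mathbb{P}^1_\La$ in $\Gr$, so it equals $M_0(\mu,\nabla)$.

Let $Z$ be the closed subset of $\Ycr_{\overline\F}$ where \eqref{naive} holds. Let $O$ be the open subset where the operator $X\mapsto X-C_0XC_0^\dagger$ on $M_2$ is invertible, the subscript denoting constant terms. Both conditions are invariant under $\phz$-conjugation.

We claim that $O\subset Z$. Lift an $\overline\F$-point of $O$ to a crystalline $C$ over $\La'$. The operator $\Phi$ of \eqref{fixed} is the sum of $\theta\mapsto C_0\theta_1C_0^\dagger u$ and a strict contraction, where $\theta_1$ is the coefficient of $u$. So $1-\Phi$ is an isometric automorphism, and \eqref{fixed} has a unique solution, with $w(\theta)\geq1$. Since $s<p\delta$, Steps 2 and 3 of the proof of Proposition \ref{gauge} apply without change. They show that the reduction of $[C]$ lies in $M_0(\mu,\nabla)$, which proves the claim.

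The curves $a\mapsto C_{a,0}$ and $c\mapsto C_{1,c\bar y}$ lie in $\Ycr_{\overline\F}$ and meet at $C_{1,0}$. The first lies in $O$ for $a\neq1$, and the second lies outside $Z$ for $c\neq0$. If $\Ycr$ were smooth, the connected component containing these curves would be irreducible. It meets $O$, so it would be contained in $Z$. This contradiction completes the proof of Theorem \ref{sharp}.
\end{proof}

\subsection{Connections to deformation rings}

We first show that crystalline Kisin modules give $G_K$-stable lattices. For trivial $\tau$ and regular $\mu$, case (i) below is \cite[Proposition 1.6]{PY}. The argument in case (ii) follows \cite[Lemma 5.4.2]{GLS15} and \cite[\S 7.2]{LLLM23}.

\begin{lemma}\label{stable}
Let $A$ be a finite flat reduced local $\La$-algebra with residue field $\F$, and let $\fM\in\Ycr(A)$. Assume one of the following:
\begin{enumerate}
\item[(i)] condition \eqref{H} holds;
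\item[(ii)] $T(\fM)\otimes_A\F\cong\rhobar|_{G_{K_\infty}}$, and the cyclotomic character $\overline\varepsilon$ is not a Jordan--H\"older factor of $\ad\rhobar$.
\end{enumerate}
Then $T=T(\fM)$ is stable under the potentially crystalline action of $G_K$ on $T[1/p]$.
\end{lemma}
\begin{proof}
(i) It suffices to treat $\sigma\in G_L$. Put $\lambda=[\epsilon^{1/p}]-1\in\Ainf$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. If $\fM'$ is the Kisin module of a lattice in a crystalline representation of $G_L$, then
\begin{equation}\label{crys}
(\sigma-1)\fM'\subset v\lambda\,(\fM'\otimes\Ainf).
\end{equation}
See \cite[Corollary 5.10]{GLS14} and \cite[Theorem 2.1.12]{Ba20}. For all $p$, this also follows from the fact that $\fM'$ comes from a prismatic $F$-crystal \cite{BS}. Indeed, $\Ainf/v\lambda$ is a $p$-torsion free $\delta$-ring in which $E$ divides $p^2$, so it is a prism over $\mathcal{O}_L$. The two maps from $W'[\![v]\!]$ to it which differ by $\sigma$ coincide.

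Apply this to a $G_K$-stable lattice in $T[1/p]$, for which $\fM'[1/p]=\fM[1/p]$ by \cite[Proposition 2.1.12]{Ki06}. So the matrix of $\sigma$ on $\fM$ is $1+X$, where $X$ has entries in $v\lambda(\Ainf\otimes A)[1/p]$. Since $\sigma$ commutes with Frobenius,
\begin{equation}\label{cocycle}
X\sigma(C)=C-\sigma(C)+C\phz(X).
\end{equation}
The $j$th component of $C-\sigma(C)$ is divisible by $u^{\delta_j}\phz(\lambda)$, and $\lambda$ divides $\phz(\lambda)$. After inverting $p$, the matrix $\sigma(C)$ is invertible modulo any power of $v$. Since $p\delta_{j-1}\geq\delta_j$, equation \eqref{cocycle} shows the following: if $u^{\min(\delta_j,b)}\lambda$ divides $X^{(j)}$ for all $j$, then so does $u^{\min(\delta_j,pb)}\lambda$. Starting from $b=1/d$, we get $X^{(j)}=u^{\delta_j}\lambda X'^{(j)}$, where $X'$ has entries in $(\Ainf\otimes A)[1/p]$.

Suppose that $X'$ is not integral. Choose $c\geq1$ minimal such that $\varpi^cX'$ is integral, and let $\overline X\neq0$ be the reduction of $\varpi^cX$ modulo $\varpi$. Its entries lie in a finite free $\mathcal{O}_{\mathbb{C}_p^\flat}$-module. Normalize the valuation there so that $u$ has valuation $1$. Then $\lambda$ has valuation $e/(p-1)$. So the valuation of $\overline X^{(j)}$ is
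\[
\delta_j+\tfrac{e}{p-1}+r_j\quad\text{with }r_j\in[0,\infty].
\]
By \eqref{cocycle} we have $\overline X\sigma(E_\mu)=C\phz(\overline X)\sigma(C^*)$. Comparing valuations gives
\[
r_j\geq pr_{j-1}+m_j+e-t_j\geq pr_{j-1}+m_j-s_j .
\]
Some $r_j$ is finite, so all of them are. Summing over $j$ now contradicts \eqref{H}. Thus $X$ is integral, and $\sigma$ preserves $T=(\fM\otimes W(\mathbb{C}_p^\flat))^{\phz=1}$.

(ii) The hypothesis forces $p>2$. Let $K^t$ be the maximal tame extension of $K$ and $P=G_{K^t}$. Since $G_K=PG_{K_\infty}$, the groups $G_K$ and $G_{K_\infty}$ have the same irreducible representations over $\F$.

We claim that $V^{G_{K_\infty}}=V^{G_K}$ for every finite $\F[G_K]$-module $V$ without $\overline\varepsilon$ as a factor. Suppose that $x$ is fixed by $G_{K_\infty}$ but not by $G_K$. Let $V'$ be an irreducible quotient of the span of the $gx-x$. The map $g\mapsto gx-x$ induces a $G_K$-equivariant homomorphism $P\to V'$, whose image spans $V'$. It cuts out an extension of $K^t$ which is abelian of exponent $p$ and contained in $K^tK_\infty$.

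The field $K^t(\pi_K^{1/p})$ is not contained in the $\Z_p$-extension $K^t(\mu_{p^\infty})$, because the valuation of $\pi_K$ is not divisible by $p$ in the value group of $K^t$. By Kummer theory over $K^t(\mu_{p^\infty})$, the finite subextensions of $K^tK_\infty/K^t$ are therefore the fields $K^t(\pi_K^{1/p^i})$. So our extension is $K^t(\pi_K^{1/p})$, and $V'\cong\overline\varepsilon$. This proves the claim.

Let $T'=\bigcap_{g\in G_K}gT$ be the largest $G_K$-stable lattice in $T$. If $T'\neq T$, choose an irreducible $G_{K_\infty}$-submodule $V_1$ of $(T\cap\varpi^{-1}T')/T'$, and extend it to $G_K$. The factors of $V_1$ and of $\varpi^{-1}T'/T'$ are factors of $\rhobar$. Applying the claim to $\Hom(V_1,\varpi^{-1}T'/T')$ shows that $V_1$ is a $G_K$-submodule. This contradicts the maximality of $T'$.
\end{proof}

We recall the resolution. The ring $R^{\mu,\tau}_{\rhobar}$ is the flat reduced quotient of the universal lifting ring whose $\La'$-points are the potentially crystalline lifts of type $(\mu,\tau)$ \cite{Ki08}. Consider the lattices in its universal \'etale $\phz$-module with descent datum which lie in $\Yle$. They are parametrized by a projective $R^{\mu,\tau}_{\rhobar}$-scheme whose structure map is an isomorphism after inverting $p$. See \cite[\S\S 1.5--1.6]{Ki08} and \cite[\S 5.3]{CL}. The argument there applies to any tame $\tau$, since $\Delta$-stability and membership in $\Yle$ are closed conditions on lattices of bounded height. The scheme $X_{\rhobar}$ is the closure of the generic fiber. It is flat and reduced.

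\begin{proof}[Proof of Theorem \ref{galois}]
(1) Let $y$ be a closed point of $X_{\rhobar}$, with Kisin module $\overline\fM$. Enlarging $\La$, we may assume that $y$ is $\F$-rational. The complete local ring $S'$ at $y$ is flat and reduced, so it embeds in the product of its $\La'$-points. At these points its Kisin module is crystalline of type $\mu$. Hence that module lies in $\Ycr(S')$.

Consider deformations $\fM$ of $\overline\fM$ in $\Ycr$, together with a basis of $T(\fM)$ lifting the basis of $\rhobar$. These have no automorphisms, since $T$ is faithful. So they are represented by a complete local Noetherian ring $S$, which is formally smooth over $\Ycr$. By Theorem \ref{main}, $S$ is equivalent to a complete local ring of $M_k(\mu,\nabla)$. In particular it is flat and reduced. There is a classifying map $\alpha:S\to S'$, and it remains to show that $\alpha$ is an isomorphism.

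By compactness, $S$ is the inverse limit of its images $A$ in finite products of $\La'$-points. Lemma \ref{stable} applies to each $A$. So the representation $T(\fM_S)$ extends to $\rho_S:G_K\to\GL_n(S)$, which is potentially crystalline of type $(\mu,\tau)$ at every $\La'$-point. Such extensions are unique. Hence $\alpha\circ\rho_S$ is the universal representation over $S'$, as one checks on $\La'$-points. In particular $\rho_S$ lifts $\rhobar$.

The pair $(\rho_S,\fM_S)$ therefore defines a map $\Spec S\to X_{\rhobar}$ centered at $y$, and so a homomorphism $\beta:S'\to S$. Both $\beta\alpha$ and $\alpha\beta$ preserve the universal objects. So they are the identity.

(2) We show that the closed fiber of $\Theta$ is a monomorphism to $\Spec\F$. Let two lattices over a nonzero $\F$-algebra have matrices $C,C'\in\LG$, and let $\gamma\in\hA[1/u]^\times$ be the transition matrix between them. Then $\phz(\gamma)=C^{-1}\gamma C'$. If $r_j$ is the least degree occurring in $\gamma^{(j)}$, this gives $r_j\leq pr_{j-1}+t_j$. Equivalently,
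\[
r_j+\delta_j\leq p(r_{j-1}+\delta_{j-1})-(m_j-t_j).
\]
The degrees of $\cA^{(j)}[1/u]$ are symmetric about $0$, so $r_j<0$ implies $r_j+\delta_j\leq0$. If this happens for one $j$, the inequality shows that $r_j+\delta_j\leq0$ for all $j$. Summing over $j$ then gives a contradiction. So $\gamma$ is integral. By symmetry $\gamma^{-1}$ is integral too, and the two lattices coincide.

Since $\Theta$ is proper over a local ring, it follows that $\Theta$ is a closed immersion. It is an isomorphism after inverting $p$, and $R^{\mu,\tau}_{\rhobar}$ is flat. So $\Theta$ is an isomorphism. Finally $s_j\leq t_j$, so \eqref{H} holds and part (1) applies with $k=0$.
\end{proof}

\end{document}
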